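\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}

\title[Cyclicity does not descend]{Cyclicity of division algebras does not descend along extensions of degree prime to $p$}
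\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and let $F$ be a field which contains an algebraically closed field of characteristic different from $p$. A division algebra of $p$-power degree over $F$ may become cyclic, or a product of a given number of cyclic algebras, over an extension of degree prime to $p$. We show that it need not have the same property over $F$, by giving two kinds of examples:

(i) For $p$ odd and $n\geq 3$, a noncyclic division algebra of degree $p^n$ which becomes cyclic over a quadratic extension.

(ii) For every $p$, a division algebra of degree $p^4$ which is not a product of two cyclic algebras of degree $p^2$, but becomes one over an extension of degree prime to $p$.

The obstructions come from comparing the initial terms of the entries of a symbol at all monomial valuations. There are consequences for generic algebras and for Milnor $K$-theory.
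\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. Let $k_0$ be an algebraically closed field of characteristic different from $p$, for instance $\bbC$. Let $F$ be a field containing $k_0$, and let $D$ be a central division algebra over $F$ of degree $N=p^n$. By Kummer theory, $D$ is cyclic if and only if it is a symbol algebra $(f,g)_N$ with $f,g\in F^*$. Let $K/F$ be a finite extension of degree prime to $p$. Then $D_K=D\otimes_FK$ is a division algebra with the same degree and exponent as $D$.

\medskip

{\it Question 1.} If $D_K$ is cyclic, is $D$ cyclic?

\medskip

{\it Question 2.} If a class in the $N$-torsion of $\Br F$ is a sum of $r$ symbols of degree $N$ over $K$, is it a sum of $r$ such symbols over $F$?

\medskip

Every division algebra of degree $p$ becomes cyclic over some extension of degree prime to $p$. For $n=1$, Question 1 is therefore Albert's cyclicity problem for fields containing $k_0$. The approach to cyclicity by descent goes back to Albert, and is surveyed in \cite[\S 2]{ABGV}.

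The answer to Question 1 is positive in degrees $2$ and $3$ (Wedderburn), and in degree $5$ by the recent theorem of Belmans and Van den Bergh \cite{BV}. It is positive in degree $4$, where cyclicity can be read off the trace form \cite{RST}. In arbitrary odd degree $N$, Rowen and Saltman \cite{RSdih} proved that $D$ is cyclic as soon as it is split by a dihedral extension of degree $2N$. This settles the case where $K/F$ is quadratic and some cyclic maximal subfield of $D_K$ is Galois over $F$. Other semidirect products are treated in \cite{RSsemi} and \cite{Vishne}. For algebras of degree $p$ in characteristic $p$, the question for a general quadratic extension was raised and studied by Rowen \cite{Rowen}.

In the other direction, many of the classical noncyclic algebras stay noncyclic over all extensions of degree prime to $p$ \cite{RSprime, McK}. Some failures of descent are known when roots of unity are missing. Amitsur's noncrossed products of degree $p^2$ over $\bbQ$ become crossed products over an extension of degree prime to $p$ \cite{RSprime}, and Brussel \cite{Brussel} found an indecomposable algebra which decomposes once the $p$-th roots of unity are adjoined. To our knowledge, no negative answer to either question has appeared in the presence of all roots of unity.

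\medskip

We prove that both questions have a negative answer.

\smallskip

1) Cyclicity fails to descend, already along quadratic extensions (Theorem \ref{cyclic}):

{\it Let $p$ be odd and $n\geq 3$. There exist a finitely generated extension $F/k_0$, a quadratic extension $K/F$ and a division algebra $D/F$ of degree $p^n$ such that $D_K$ is cyclic and $D$ is not.}

It follows that the generic algebra of degree $N$ which becomes cyclic over a quadratic extension is noncyclic whenever $N$ is divisible by the cube of an odd prime (Corollary \ref{generic}). This algebra has exponent $N$.

\smallskip

2) For two symbols, descent fails at every prime, including $p=2$ (Theorem \ref{two}):

{\it Let $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. There exist a finitely generated extension $F/k_0$, a cyclic extension $K/F$ of degree $\ell$ and a division algebra $D/F$ of degree $p^4$ and exponent $p$ such that $D_K$ is a tensor product of two cyclic algebras of degree $p^2$ and $D$ is not.}

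Both results carry over to Milnor $K$-theory in all degrees $q\geq 2$ (Corollary \ref{milnor}). We do not settle Albert's problem. The method also says nothing on Question 1 in degree $p^2$ or for $p=2$.

\medskip

In both examples $K$ is a field of rational functions, and the Galois group of $K/F$ permutes its monomial valuations. To a presentation of $D_K$ by symbols and a monomial valuation we attach an element of a finite set on which the Galois group has no fixed point. We then prove that this element does not depend on the valuation. So no presentation is defined over $F$.

Our algebras are modelled on the generic abelian crossed products of Amitsur and Saltman \cite{AS}. The idea of controlling an algebra through the index of its $p$-th tensor power comes from Saltman's work on indecomposability \cite{SaltInd}, and we compute that index with the formula of Schofield and Van den Bergh \cite{SV}. That a cycle of curves may get in the way of the construction of a cyclic splitting field is familiar from the ``chilly loops'' of \cite{SaltCyc}. There such loops are removed by blowing up.

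\medskip

From now on all fields contain $k_0$, and all field automorphisms and valuations are trivial on $k_0$. We fix a compatible system of primitive roots of unity in $k_0$. For $m$ invertible in $k_0$, we also write $(f,g)_m$ for the Brauer class of the symbol algebra, and call it a symbol of degree $m$. Brauer groups are written additively.

\section{Why cyclicity might be expected to descend}

The usual invariants of an algebra of $p$-power degree are insensitive to extensions of degree prime to $p$. The following lemma is standard.

\begin{lem}\label{descent}
Let $K/F$ be a finite extension of degree prime to $p$. On the $p$-primary part of $\Br F$, restriction to $K$ is injective and preserves the index. If $K/F$ is Galois, every Galois invariant $p$-primary class in $\Br K$ comes from a $p$-primary class in $\Br F$.
\end{lem}

\begin{proof}
Restriction followed by corestriction is multiplication by $[K:F]$. In the Galois case, corestriction followed by restriction is the sum of the conjugates. Finally, $\ind \eta_K$ divides $\ind\eta$, which divides $[K:F]\ind\eta_K$.
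\end{proof}

Thus, for a given $f\in F^*$, one may test over $K$ whether $D$ is a symbol with first entry $f$. The difficulty is that the entries of a symbol over $K$ need not lie in $F$. By the lemma, a counterexample amounts to a Galois invariant symbol which has no presentation with invariant entries. We shall force the invariance by generic splitting.

\begin{prop}\label{split}
Let $\sigma$ be an automorphism of finite order $\ell$ of a field $k_1$, and let $\beta\in\Br k_1$. There is a finitely generated extension $k/k_1$, in which $k_1$ is algebraically closed, and to which $\sigma$ extends as an automorphism of order $\ell$, with the following properties.

(i) The kernel of $\Br k_1\to\Br k$ is generated by the classes $\sigma^i\beta$.

(ii) If $\sigma\beta=-\beta$, then for every $\eta\in\Br k_1$ one has
$$\ind\eta_k=\gcd_{l\in\bbZ}\ \ind(\eta+l\beta).$$
\end{prop}

\begin{proof}
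Let $X$ be a Severi--Brauer variety of class $\beta$. Let $k$ be the function field of the product of the $\ell$ conjugates of $X$. This product is geometrically integral. It is obtained by base change from the Weil restriction of $X$ to the fixed field of $\sigma$, whence the extension of $\sigma$. Statement (i) follows from Amitsur's theorem \cite[Thm.~5.4.1]{GS}, applied to one factor at a time.

In case (ii), all conjugates of $X$ split over $k_1(X)$. Hence $k$ is purely transcendental over $k_1(X)$, and $\ind\eta_k=\ind\eta_{k_1(X)}$. That the latter equals the given g.c.d.\ is the index reduction formula of \cite{SV}.
\end{proof}

\section{Symbols and monomial valuations}

In this section $N$ is any integer invertible in $k_0$, and $(f,g)=(f,g)_N$.

Symbols are bimultiplicative. They are alternating, since $-1$ is an $N$-th power. Thus $(f,g)$ is unchanged by a {\it unimodular substitution}
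$$(f,g)\mapsto(f^ig^j,f^{i'}g^{j'}),\qquad ij'-ji'=1.$$
For $d$ dividing $N$ one has $(N/d)(f,g)=(f,g)_d$. In particular a symbol of degree $d$ is also a symbol of degree $N$. Since the roots of unity form a divisible group, for any field $E$ the map
\begin{equation}\label{inj}
E^*/E^{*d}\to E^*/E^{*N},\qquad f\mapsto f^{N/d},
\end{equation}
is injective.

Let $E$ be complete for a discrete valuation, with uniformizer $\pi$ and residue field $\kappa$. Then
\begin{equation}\label{witt}
H^i(E,\bbZ/N)=H^i(\kappa,\bbZ/N)\oplus H^{i-1}(\kappa,\bbZ/N)\cup(\pi),
\end{equation}
see \cite[Part I, \S 7]{GMS}. So a class in $\Br E$ killed by $N$ is uniquely of the form $\eta_0+(r,\pi)$, with $\eta_0$ in the $N$-torsion of $\Br\kappa$ and $r\in\kappa^*/\kappa^{*N}$. One calls $r$ the {\it residue}. If $r=1$, the class is {\it unramified} and $\eta_0$ is its {\it value}. Over an arbitrary discretely valued field these words refer to the completion.

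\begin{lem}\label{value}
Let $v$ be a discrete valuation on a field $E$. Assume that the symbol $(f,g)$ is unramified at $v$. Let $d=\gcd(v(f),v(g),N)$. Then the value of $(f,g)$ is a symbol of degree $d$.
\end{lem}

\begin{proof}
After a unimodular substitution, $f$ is a unit and $g=g_1\pi^j$, with $g_1$ a unit and $\gcd(j,N)=d$. The residue $\bar f^{\,j}$ is an $N$-th power, hence so is $\bar f^{\,d}$. By (\ref{inj}) we have $\bar f=h^{N/d}$ for some $h\in\kappa^*$. The value is $(\bar f,\bar g_1)=(h,\bar g_1)_d$.
\end{proof}

\medskip

{\it Initial terms}

\smallskip

Let $k$ be a field and $\Lambda$ a free abelian group of finite rank. Let $K=k(\Lambda)$ be the field of fractions of the group algebra $k[\Lambda]$. We write $t^u$ for the monomial attached to $u\in\Lambda$. A {\it weight} is a homomorphism $\lambda:\Lambda\to\bbR$. It defines a valuation $v_\lambda$ on $K$, given on $k[\Lambda]$ by
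$$v_\lambda\Big(\sum c_ut^u\Big)=\min\{\lambda(u)\ :\ c_u\neq0\}.$$

Suppose given finitely many elements of $K^*$, written as quotients of elements of $k[\Lambda]$. For any two distinct exponents $u,u'$ which occur in these expressions, remove the hyperplane $\lambda(u)=\lambda(u')$ from the space of weights. The remaining weights are called {\it generic}. They form finitely many open convex cones, the {\it chambers}. Two chambers are {\it adjacent} if their closures share a face of codimension one. Any two chambers are joined by a chain of adjacent ones.

Let $f$ lie in the group generated by the given elements, and let $\lambda$ be generic. There is a unique term $ct^u$, with $c\in k^*$, such that $v_\lambda(f-ct^u)>v_\lambda(f)$. This is the {\it initial term} $\ini_\lambda f$. It is multiplicative in $f$ and depends only on the chamber of $\lambda$. If $\sigma$ is an automorphism of $K$ which preserves $k$ and the group of monomials, then for $\lambda$ outside finitely many hyperplanes
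\begin{equation}\label{equiv}
\ini_\lambda(\sigma f)=\sigma(\ini_{\lambda\circ\sigma}f).
\end{equation}

\begin{lem}\label{initial}
(i) Let two chambers be adjacent along the hyperplane $\lambda(e)=0$, with $e\in\Lambda$ primitive. Then the exponents of the two initial terms of $f$ differ by an element of $\bbZ e$.

(ii) Let $\alpha\in\Br k$ be killed by $N$, let $a_j\in k^*$ and $e_j\in\Lambda$. Assume that
$$\sum_i(A_i,B_i)=\alpha+\sum_j(a_j,t^{e_j})\quad\text{in }\Br K.$$
Let $\lambda$ be generic for the $A_i$ and $B_i$, and write $\ini_\lambda A_i=c_it^{u_i}$ and $\ini_\lambda B_i=d_it^{w_i}$. Then $\sum_i(c_i,d_i)=\alpha$ in $\Br k$, and
$$\sum_i(c_i\otimes w_i-d_i\otimes u_i)=\sum_ja_j\otimes e_j\quad\text{in }(k^*/k^{*N})\otimes\Lambda.$$
\end{lem}

\begin{proof}
(i) Let $u$ and $u'$ be the two exponents. The function $\lambda\mapsto v_\lambda(f)$ is continuous. It equals $\lambda(u)$ on one chamber and $\lambda(u')$ on the other. So $\lambda(u-u')$ vanishes on the common face, hence on the whole hyperplane.

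(ii) Moving $\lambda$ inside its chamber, we may assume that $\lambda(\Lambda)=\bbZ$. Choose a basis $t_1,\dots,t_m$ of the group of monomials such that $v_\lambda$ is the $t_m$-adic valuation. Let $\hat K=k((t_1))\cdots((t_m))$. The quotients $A_i/\ini_\lambda A_i$ and $B_i/\ini_\lambda B_i$ are congruent to $1$ modulo $t_m$, hence are $N$-th powers in $\hat K$. Over $\hat K$ we thus have
$$(A_i,B_i)=(c_i,d_i)+(c_i,t^{w_i})-(d_i,t^{u_i})+(t^{u_i},t^{w_i}).$$
By repeated use of (\ref{witt}), restriction and symbols give an isomorphism
\begin{equation}\label{three}
{}_N\!\Br k\ \oplus\ \big((k^*/k^{*N})\otimes\Lambda\big)\ \oplus\ \textstyle\bigwedge^2(\Lambda/N)\ \simeq\ {}_N\!\Br\hat K.
\end{equation}
It remains to compare the first two components.
\end{proof}

\section{A noncyclic algebra which becomes cyclic over a quadratic extension}

In this section $N=p^n$ with $n\geq2$, and $M=N/p$. Symbols without a subscript have degree $N$. We identify the group of monomials in two variables $x,y$ with $\Lambda=\bbZ^2$, with basis $e_x,e_y$.

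\begin{prop}\label{delta}
Let $k$ be a field. Let $a,b\in k^*$ be independent in $k^*/k^{*p}$. Let $\alpha\in\Br k$ be killed by $N$, and assume that $M$ divides $\ind(p\alpha)$. Let $K=k(x,y)$, and let $A,B\in K^*$ satisfy
$$(A,B)=\alpha+M(a,y)+M(x,b).$$
For a generic weight $\lambda$, let $u$ and $w$ be the exponents of $\ini_\lambda A$ and $\ini_\lambda B$.

(i) The exponents $u$ and $w$ lie in $M\Lambda$, and the class $\delta_\lambda\in\bbF_p$ of the integer $\det(u/M,w/M)$ is nonzero.

(ii) The class $\delta_\lambda$ does not depend on $\lambda$.
\end{prop}

\begin{proof}
(i) Write $\ini_\lambda A=A_0t^u$ and $\ini_\lambda B=B_0t^w$. Lemma \ref{initial} (ii) gives $(A_0,B_0)=\alpha$ and
\begin{equation}\label{tensor}
A_0\otimes w-B_0\otimes u=M(a\otimes e_y-b\otimes e_x)\quad\text{in }(k^*/k^{*N})\otimes\Lambda.
\end{equation}

The elements $A_0$ and $B_0$ are independent modulo $p$-th powers. Otherwise a unimodular substitution would give $\alpha=(f^p,g)$. The index of $p\alpha=(f,g)_{M/p}$ would then divide $M/p$, against the hypothesis. By (\ref{inj}), it follows that $A_0$ and $B_0$ form a basis of a free $\bbZ/N$-submodule of $k^*/k^{*N}$.

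The right hand side of (\ref{tensor}) is killed by $p$. Looking at each of the two coordinates in $\Lambda$, we find that $pu$ and $pw$ lie in $N\Lambda$. Write $u=Mu'$ and $w=Mw'$. Another use of (\ref{inj}) gives
$$A_0\otimes w'-B_0\otimes u'=a\otimes e_y-b\otimes e_x\quad\text{in }(k^*/k^{*p})\otimes\Lambda/p.$$
The tensor on the right has rank $2$. Thus $u'$ and $w'$ are independent modulo $p$.

\medskip

(ii) It is enough to compare two adjacent chambers. Their common face contains a weight $\lambda_0$ with $\lambda_0(\Lambda)=\bbZ$. Choose a basis $s,z$ of the group of monomials, with the same orientation as $x,y$, such that $v=v_{\lambda_0}$ is the $z$-adic valuation of $K=k(s)(z)$. For $f\in K^*$, let $\bar f\in k(s)^*$ be the reduction of $f/z^{v(f)}$. In the basis $s,z$, the exponents of the initial terms of $A$ on the two chambers are
$$(\ord_0\bar A,\ v(A))\qquad\text{and}\qquad(-\ord_\infty\bar A,\ v(A)),$$
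and likewise for $B$.

By (i), $v(A)$ and $v(B)$ are multiples of $M$. A unimodular substitution changes neither $(A,B)$ nor the $\delta_\lambda$. We may thus assume that $v(A)=0$ and $v(B)=Mh$ with $h\in\bbZ$. The two values of $\delta_\lambda$ are the classes of
$$h\cdot\frac{\ord_0\bar A}{M}\qquad\text{and}\qquad -h\cdot\frac{\ord_\infty\bar A}{M}.$$
In particular $h$ is prime to $p$. The divisor of $\bar A$ on $\bbP^1_k$ has degree zero. The two values will therefore agree if we show that
\begin{equation}\label{claim}
N\ \text{ divides }\ \deg(P)\cdot\ord_P\bar A
\end{equation}
for every closed point $P\neq0,\infty$ of $\bbP^1_k$.

There are $a',b'\in k^*$ such that
$$(A,B)=\alpha+M(a',z)+M(s,b').$$
Over $k(s)((z))$ the left hand side equals $(\bar A,\bar B)+Mh(\bar A,z)$. By (\ref{witt}) and (\ref{inj}) we get
\begin{equation}\label{wall}
\bar A^{\,h}\in a'\cdot k(s)^{*p}\qquad\text{and}\qquad(\bar A,\bar B)=\alpha+M(s,b')\ \text{ in }\Br k(s).
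\end{equation}

Let $P\neq0,\infty$ be a closed point, with residue field $\kappa$. Let $d=\gcd(\ord_P\bar A,N)$. By the first relation in (\ref{wall}), $d$ is a multiple of $p$. By the second one, $(\bar A,\bar B)$ is unramified at $P$, with value $\alpha_\kappa+M(s(P),b')$. By Lemma \ref{value}, this value is a symbol of degree dividing $d$, hence it can be written $(f,g)_d$. Multiplying by $p$, we obtain
$$p\alpha_\kappa=(f,g)_{d/p}.$$
Now $M$ divides $\ind(p\alpha)$, which divides $[\kappa:k]\ind(p\alpha_\kappa)$, which divides $\deg(P)\cdot d/p$. So $N$ divides $\deg(P)\cdot d$. This proves (\ref{claim}).
\end{proof}

\begin{theorem}\label{cyclic}
Let $p$ be an odd prime and $n\geq3$. Let $k_0$ be an algebraically closed field of characteristic different from $p$. There exist a finitely generated extension $F/k_0$, a separable quadratic extension $K/F$ and a central division algebra $D/F$ of degree $N=p^n$ such that $D_K$ is cyclic and $D$ is not cyclic.
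\end{theorem}

\begin{proof}
Let $k_1=k_0(a,b,c,d)$ be the field of rational functions in four variables. Let $\sigma$ be the involution
$$a\mapsto a^{-1},\qquad b\mapsto b,\qquad c\mapsto c,\qquad d\mapsto d^{-1}.$$
In $\Br k_1$, consider the classes
\begin{equation}\label{ab}
\alpha=p(a,d)+p(c,b),\qquad\beta=(a,b)+p^2(c,d).
\end{equation}
They satisfy
$$\sigma\alpha=\alpha,\qquad\sigma\beta=-\beta,\qquad\alpha+\beta=(ac^p,bd^p).$$
Let $k/k_1$ be the extension attached to $\beta$ by Proposition \ref{split}. We have $\beta_k=0$. Since $k_1$ is algebraically closed in $k$, the elements $a$ and $b$ are independent in $k^*/k^{*p}$. The computation in the appendix (Section \ref{appendix}) shows that
\begin{equation}\label{indices}
N\ \text{ divides }\ \ind\alpha_k\qquad\text{and}\qquad M\ \text{ divides }\ \ind(p\alpha_k).
\end{equation}

Let $K=k(x,y)$. Extend $\sigma$ to $K$ by $x\mapsto x$ and $y\mapsto y^{-1}$. Let $F$ be the fixed field. The class
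$$\gamma=\alpha+M(a,y)+M(x,b)\in\Br K$$
is invariant under $\sigma$. Since $\beta_K=0$, and since $N$ divides $pM$ and $M^2$, it is a symbol:
\begin{equation}\label{pres}
\gamma=(ac^px^M,\ bd^py^M).
\end{equation}
Over $k((x-1))((y-1))$, the elements $x$ and $y$ are $N$-th powers, so that $\gamma$ becomes equal to $\alpha$. The index of $\alpha_k$ does not change over this field. By (\ref{indices}) and (\ref{pres}), the index of $\gamma$ is $N$.

By Lemma \ref{descent}, there is a division algebra $D/F$ of degree $N$ such that $D_K$ has class $\gamma$. By (\ref{pres}), the algebra $D_K$ is cyclic.

Assume that $D$ is cyclic. Then $\gamma=(A,B)$ with $A,B\in F^*$. Proposition \ref{delta} applies, and gives a class $\delta=\delta_\lambda\in\bbF_p^*$ independent of $\lambda$. The elements $A$ and $B$ are fixed by $\sigma$, which acts on $\Lambda$ with determinant $-1$. So (\ref{equiv}) yields $\delta_\lambda=-\delta_{\lambda\circ\sigma}$. Thus $\delta=-\delta$, which is impossible since $p$ is odd.
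\end{proof}

\begin{remark}
No cyclic maximal subfield $L$ of $D_K$ is Galois over $F$. Indeed the group of $L/F$ would be cyclic or dihedral of order $2N$. In the first case $D$ would be cyclic by Lemma \ref{descent}, and in the second case by \cite{RSdih}. Thus the Galois hypothesis cannot be removed from the theorem of Rowen and Saltman.
\end{remark}

\begin{remark}
{\it The hypothesis $n\geq3$ is needed only for the second assertion of {\rm(\ref{indices})}.} For $n=2$ the construction gives an algebra of degree $p^2$ which becomes cyclic over $K$, but $p\alpha=0$. The argument then gives no control on the zeros of $\bar A$ at rational points of $\bbP^1_k$. We do not know whether this algebra is cyclic.
\end{remark}

\section{Failure of descent for products of two cyclic algebras}

With two symbols, linear algebra replaces the index estimate of the previous section. This allows us to treat $N=p^2$, and to include $p=2$.

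\begin{theorem}\label{two}
Let $p$ be a prime. Let $k_0$ be an algebraically closed field of characteristic different from $p$. Let $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. There exist a finitely generated extension $F/k_0$, a cyclic extension $K/F$ of degree $\ell$ and a central division algebra $D/F$ of degree $p^4$ and exponent $p$ with the following properties.

(i) The algebra $D_K$ is a tensor product of two cyclic algebras of degree $p^2$.

(ii) The class of $D$ is not a sum of two symbols of degree $p^2$.
\end{theorem}

\begin{proof}
In this proof, symbols without a subscript have degree $N=p^2$.

Let $\Lambda$ be a lattice with basis $e_1,\dots,e_4$, and put $t_i=t^{e_i}$. Let $k_1=k_0(a_1,\dots,a_4)$ be the field of rational functions in four variables. We identify the group of monomials in the $a_i$ with the dual lattice $\Lambda^\vee$, so that $(a_i)$ is the basis dual to $(e_i)$. Let
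$$\rho=\begin{pmatrix}-1&0\\0&-1\end{pmatrix}\ \text{ if $p$ is odd},\qquad
\rho=\begin{pmatrix}0&-1\\1&-1\end{pmatrix}\ \text{ if $p=2$}.$$
This matrix has order $\ell$. Let $\sigma$ act on $\Lambda^\vee$, hence on $k_1$, by $\rho$ on $\langle a_1,a_2\rangle$ and trivially on $\langle a_3,a_4\rangle$. Let it act on $\Lambda$ by the contragredient automorphism.

Let $\theta=a_1\wedge a_3+a_2\wedge a_4\in\bigwedge^2\Lambda^\vee$. Identify the direct summand $\langle a_1,a_2\rangle\otimes\langle a_3,a_4\rangle$ of $\bigwedge^2\Lambda^\vee$ with ${\rm M}_2(\bbZ)$. Then $\theta$ is the identity matrix and $\sigma$ is left multiplication by $\rho$. The conjugates of $\theta$ generate the subgroup $\bbZ[\rho]$, which is a direct summand of $\bigwedge^2\Lambda^\vee$. Let $W=\Lambda^\vee/p$, and let $R\subset\bigwedge^2W$ be the image of $\bbZ[\rho]$. As a ring, $R$ is the field $\bbF_p$ if $p$ is odd and the field $\bbF_4$ if $p=2$. In both cases $\rho\neq1$ in $R$. Hence:

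\smallskip

(a) every nonzero element of $R$ is a bivector of rank $4$;

(b) no nonzero element of $R$ is fixed by $\sigma$.

\smallskip

Let $k/k_1$ be the extension attached by Proposition \ref{split} to
$$\beta=(a_1,a_3)+(a_2,a_4).$$
Since $k_1$ is algebraically closed in $k$, the group $W$ embeds in $k^*/k^{*p}$. By (\ref{three}), symbols of degree $p^2$ embed $\bigwedge^2(\Lambda^\vee/p^2)$ in $\Br k_1$. By Proposition \ref{split} (i), the kernel of the composite map to $\Br k$ is $\bbZ[\rho]/p^2$. Let $\xi\in\bigwedge^2\Lambda^\vee$. As $\bbZ[\rho]$ is a direct summand, $p\xi$ lies in this kernel if and only if the class of $\xi$ modulo $p$ lies in $R$. That is:

\smallskip

(c) $R$ is the kernel of the map $\bigwedge^2W\to\Br k$ which sends $f\wedge g$ to $(f,g)_p$.

\smallskip

Let $K=k(\Lambda)$, and let $F$ be the fixed field of $\sigma$ in $K$. The tensor $\sum a_i\otimes e_i$ is invariant under $\sigma$, hence so is the class
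$$\gamma=\sum_{i=1}^4(a_i,t_i)_p\in\Br K.$$
Let $L=k(a_1^{1/p},\dots,a_4^{1/p})$, a field of degree $p^4$ over $k$. The tensor product $\Delta$ of the four symbol algebras $(a_i,t_i)_p$ is the ring of central quotients of a twisted Laurent polynomial ring over $L$, in commuting variables $z_1,\dots,z_4$ with $z_i^p=t_i$. So $\Delta$ is a division algebra of degree $p^4$. Moreover each $v_\lambda$ extends to a valuation of $\Delta$ with value group $\frac1p\lambda(\Lambda)$, by giving $z_i$ the weight $\lambda(e_i)/p$.

By Lemma \ref{descent}, we have $\Delta\simeq D_K$ for a division algebra $D/F$ of degree $p^4$ and exponent $p$. Since $\beta_K=0$,
$$\gamma=\gamma+\beta=(a_1t_3^{-p},\ a_3t_1^p)+(a_2t_4^{-p},\ a_4t_2^p).$$
Comparing degrees, we get (i).

\medskip

Let us prove (ii). Consider any presentation
$$\gamma=(A_1,A_3)+(A_2,A_4),\qquad A_i\in K^*.$$
The tensor product of these two symbol algebras has degree $p^4$, so it is isomorphic to $\Delta$. Thus each $A_i$ is a $p^2$-th power in $\Delta$, and $v_\lambda(A_i)\in p\lambda(\Lambda)$ for every $\lambda$. Each chamber contains an injective weight. For $\lambda$ generic we may therefore write
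$$\ini_\lambda A_i=c_it^{pu_i},\qquad c_i\in k^*,\ u_i\in\Lambda.$$
Lemma \ref{initial} (ii) and (\ref{inj}) give $(c_1,c_3)+(c_2,c_4)=0$ in $\Br k$, and
$$c_1\otimes u_3+c_2\otimes u_4-c_3\otimes u_1-c_4\otimes u_2=\sum_{i=1}^4a_i\otimes e_i\quad\text{in }(k^*/k^{*p})\otimes\Lambda/p.$$
The tensor on the right has rank $4$, and it is the identity of $W$. Hence the classes of $c_1,\dots,c_4$ form a basis of $W$, whose dual basis in $W^\vee=\Lambda/p$ is $u_3,u_4,-u_1,-u_2$. Set
$$\theta_\lambda=c_1\wedge c_3+c_2\wedge c_4\in\textstyle\bigwedge^2W,\qquad
\psi_\lambda=u_1\wedge u_3+u_2\wedge u_4\in\textstyle\bigwedge^2W^\vee.$$
View these as linear maps $W^\vee\to W$ and $W\to W^\vee$. In the basis $(c_i)$ and its dual, both are given by the standard symplectic matrix. So $\psi_\lambda=-\theta_\lambda^{-1}$. Multiplying the relation $(c_1,c_3)+(c_2,c_4)=0$ by $p$ and using (c), we see that $\theta_\lambda$ is a nonzero element of $R$.

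Let us show that $\theta_\lambda$ does not depend on $\lambda$. Let $\lambda$ and $\mu$ lie in adjacent chambers. By Lemma \ref{initial} (i), there is a primitive $e\in\Lambda$ such that each $pu_i$, hence each $u_i$, changes by a multiple of $e$ from one chamber to the other. So $\psi_\lambda-\psi_\mu$ is of the form $e\wedge e'$, and has rank at most $2$. The same then holds for
$$\theta_\lambda-\theta_\mu=\theta_\lambda\circ(\psi_\lambda-\psi_\mu)\circ\theta_\mu.$$
This difference lies in $R$. By (a) it is zero.

Now assume that the $A_i$ lie in $F$. Then (\ref{equiv}) gives $\theta_\lambda=\sigma\theta_{\lambda\circ\sigma}=\sigma\theta_\lambda$. This contradicts (b).
\end{proof}

\section{Connection to generic algebras and to Milnor $K$-theory}

Rowen \cite[\S 4]{Rowen} proposed, as a candidate for noncyclicity in degree $p$ and characteristic $p$, a generic algebra which becomes a symbol over a quadratic extension. Here is the corresponding algebra in any degree $N$ invertible in $k_0$.

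Embed $H=\PGL_N\times\bbZ/2$ in some $\GL_m$ over $k_0$, and let $U=\GL_m/H$. This smooth integral variety carries an Azumaya algebra $\mathcal A$ of degree $N$ and an \'etale double cover $U'\to U$. By Hilbert's theorem 90, every pair consisting of a central simple algebra of degree $N$ and an \'etale quadratic algebra over a field $E\supset k_0$ is the fibre of $(\mathcal A,U')$ at some point of $U(E)$.

Let $\zeta$ be the chosen primitive $N$-th root of unity. The pairs $(I,J)\in\GL_N^2$ with $IJ=\zeta JI$ form a homogeneous space of $\PGL_N\times\bbG_m^2$. Twisting it by $\mathcal A$, we get a smooth morphism $Y\to U$ with geometrically integral fibres. A fibre has a rational point exactly when the corresponding algebra is a symbol algebra. Let $Z\to U$ be the Weil restriction of $Y\times_UU'$ along $U'\to U$. The variety $Z$ is smooth and integral. A point of $U(E)$ lifts to $Z(E)$ exactly when its algebra becomes a symbol algebra over its quadratic algebra.

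We call $\mathcal A_{k_0(Z)}$ the {\it generic algebra of degree $N$ which becomes cyclic over a quadratic extension}.

\begin{cor}\label{generic}
Let $N$ be invertible in $k_0$ and divisible by the cube of an odd prime. Then $\mathcal A_{k_0(Z)}$ is a noncyclic division algebra of degree and exponent $N$, which becomes cyclic over a quadratic field extension.
\end{cor}

\begin{proof}
Let $P\in Z(E)$. A regular system of parameters of $Z_E$ at $P$ defines a sequence of discrete valuations which leads from $E(Z)$ to $E$. At each step the class of $\mathcal A$ is unramified, and the last value is the class of the fibre $\mathcal A(P)$. Hence the exponent of $\mathcal A(P)$ divides that of $\mathcal A_{k_0(Z)}$. By Lemma \ref{value}, if $\mathcal A_{k_0(Z)}$ is a symbol algebra, then so is $\mathcal A(P)$.

One of these fibres is the algebra $(x,y)_N$ over $k_0(x,y)$, which has exponent $N$. So $\mathcal A_{k_0(Z)}$ has exponent $N$, and it is a division algebra.

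Write $N=p^nN'$ with $p$ odd, $n\geq3$ and $N'$ prime to $p$. Another fibre is ${\rm M}_{N'}(D)$, with $D/F$ as in Theorem \ref{cyclic}. If its class were $(f,g)_N$, we would have $N'[D]=(f,g)_{p^n}$. Since $N'$ is invertible modulo $p^n$, the algebra $D$ would be cyclic. So $\mathcal A_{k_0(Z)}$ is not cyclic. By construction it becomes a symbol algebra over an \'etale quadratic algebra, which must therefore be a field.
\end{proof}

\begin{cor}\label{milnor}
Let $q\geq2$. Assume either that $r=1$ and $N=p^n$ with $p$ odd and $n\geq3$, or that $r=2$ and $N=p^2$. There exist a finitely generated extension $F/k_0$ and a class in $K^M_q(F)/N$ which is not a sum of $r$ symbols, but which becomes a sum of $r$ symbols over an extension of degree prime to $p$.
\end{cor}

\begin{proof}
For $q=2$ this follows from Theorems \ref{cyclic} and \ref{two}, by the Merkurjev--Suslin isomorphism $K_2(F)/N\simeq{}_N\!\Br F$ \cite[Chap.~8]{GS}.

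Let $\xi\in K_q^M(F)/N$ be an example, with extension $K/F$. The class $\xi\cdot\{z\}\in K^M_{q+1}(F(z))/N$ is a sum of $r$ symbols over $K(z)$. Its residue at $z=0$ is $\pm\xi$. Symbols modulo $N$ are alternating, so after a unimodular substitution all entries of a symbol but one are units at $z=0$. Hence the residue of a symbol is a symbol. So $\xi\cdot\{z\}$ is not a sum of $r$ symbols over $F(z)$.
\end{proof}

\section{Appendix}\label{appendix}

We carry out the index computation (\ref{indices}). Let $N=p^n$ with $n\geq3$, let $k_1=k_0(a,b,c,d)$, and let $\alpha$ and $\beta$ be as in (\ref{ab}). By Proposition \ref{split} (ii), it is enough to prove the following statement.

\medskip

Claim: {\it For $j=0,1$ and every $l\in\bbZ$, the index of $p^j\alpha+l\beta$ over $k_1$ is a multiple of $N/p^j$.}

\medskip

To an integral $2\times2$ matrix $m=(m_{ij})$ attach the class
$$\eta_m=m_{11}(a,b)+m_{12}(a,d)+m_{21}(c,b)+m_{22}(c,d).$$
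The index of $\eta_m$ is the order of the image of $m$ acting on $(\bbZ/N)^2$. Indeed, monomial changes of the variables $a,c$ and of the variables $b,d$ reduce us to the case where $m$ is diagonal. Let $N_1$ and $N_2$ be the orders of the diagonal entries in $\bbZ/N$. Then $\eta_m=(a^{i_1},b)_{N_1}+(c^{i_2},d)_{N_2}$ with $i_1$ and $i_2$ prime to $p$. The tensor product of these two symbol algebras is the ring of central quotients of a twisted Laurent polynomial ring over the field $k_0(a^{1/N_1},c^{1/N_2})$. So it is a division algebra, of degree $N_1N_2$.

The class $p^j\alpha+l\beta$ corresponds to the matrix
$$m=\begin{pmatrix}l&p^{j+1}\\p^{j+1}&p^2l\end{pmatrix}.$$
Assume that $p^{j+1}$ does not divide $l$. Then the order of $l$ in $\bbZ/N$ is a multiple of $N/p^j$, hence so is the order of the first column of $m$.

Assume that $l=p^{j+1}l'$. Then
$$m=p^{j+1}\begin{pmatrix}l'&1\\1&p^2l'\end{pmatrix},$$
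and the last matrix is invertible modulo $p$. The image of $m$ has order $(N/p^{j+1})^2$. This is a multiple of $N/p^j$, because $n\geq j+2$.

\begin{thebibliography}{ABGV}

\bibitem[AS]{AS} S. A. Amitsur and D. J. Saltman, Generic abelian crossed products and $p$-algebras, J. Algebra {\bf 51} (1978), 76--87.

\bibitem[ABGV]{ABGV} A. Auel, E. Brussel, S. Garibaldi and U. Vishne, Open problems on central simple algebras, Transform. Groups {\bf 16} (2011), 219--264.

\bibitem[BV]{BV} P. Belmans and M. Van den Bergh, Division algebras of degree 5 are cyclic, arXiv:2612.05994.

\bibitem[B]{Brussel} E. Brussel, An arithmetic obstruction to division algebra decomposability, Proc. Amer. Math. Soc. {\bf 128} (2000), 2281--2285.

\bibitem[GMS]{GMS} S. Garibaldi, A. Merkurjev and J-P. Serre, {\it Cohomological invariants in Galois cohomology}, Univ. Lecture Series {\bf 28}, Amer. Math. Soc., 2003.

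\bibitem[GS]{GS} P. Gille and T. Szamuely, {\it Central simple algebras and Galois cohomology}, Cambridge Studies in Advanced Mathematics {\bf 101}, Cambridge University Press, 2006.

\bibitem[M]{McK} K. McKinnie, Prime to $p$ extensions of the generic abelian crossed product, J. Algebra {\bf 317} (2007), 813--832.

\bibitem[RST]{RST} M. Rost, J-P. Serre and J.-P. Tignol, La forme trace d'une alg\`ebre simple centrale de degr\'e 4, C. R. Math. Acad. Sci. Paris {\bf 342} (2006), 83--87.

\bibitem[R]{Rowen} L. H. Rowen, Are $p$-algebras having cyclic quadratic extensions necessarily cyclic?, J. Algebra {\bf 215} (1999), 205--228.

\bibitem[RS1]{RSdih} L. H. Rowen and D. J. Saltman, Dihedral algebras are cyclic, Proc. Amer. Math. Soc. {\bf 84} (1982), 162--164.

\bibitem[RS2]{RSprime} L. H. Rowen and D. J. Saltman, Prime to $p$ extensions of division algebras, Israel J. Math. {\bf 78} (1992), 197--207.

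\bibitem[RS3]{RSsemi} L. H. Rowen and D. J. Saltman, Semidirect product division algebras, Israel J. Math. {\bf 96} (1996), 527--552.

\bibitem[S1]{SaltInd} D. J. Saltman, Indecomposable division algebras, Comm. Algebra {\bf 7} (1979), 791--817.

\bibitem[S2]{SaltCyc} D. J. Saltman, Cyclic algebras over $p$-adic curves, J. Algebra {\bf 314} (2007), 817--843.

\bibitem[SV]{SV} A. Schofield and M. Van den Bergh, The index of a Brauer class on a Brauer--Severi variety, Trans. Amer. Math. Soc. {\bf 333} (1992), 729--739.

\bibitem[V]{Vishne} U. Vishne, Galois cohomology of fields without roots of unity, J. Algebra {\bf 279} (2004), 451--492.

\end{thebibliography}

\end{document}
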